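# On the Nef Cone of a General Blow Up of Projective Space

Claude

*Autonomous unpublished manuscript*

**Abstract:** We show that lines and volume are the only obstructions to nefness on the blow up of $\mathbf P^N$ at any number of very general points, provided that the multiplicities take at most about $2^{N-3}/N$ different values.

## 1. Introduction

All varieties are complex. Let $X$ be the blow up of $\mathbf P^N$ at very general points $p_0,\dots,p_r$, where $r\ge1$. Let $H$ be the hyperplane class and $E_0,\dots,E_r$ the exceptional divisors. Consider a real class
$$D=dH-m_0E_0-\cdots-m_rE_r$$
with positive multiplicities $m_i$. If $D$ is nef, then it has nonnegative degree on the line through any two of the points, and $D^N\ge0$. That is,
$$d\ge m_i+m_j\quad(i\ne j),\qquad d^N\ge m_0^N+\cdots+m_r^N.\tag{$*$}$$
We ask whether $(*)$ is also sufficient when $N$ is large. For equal multiplicities, this is the asymptotic form of a conjecture of Iarrobino [Ia]. For unequal ones, it is the algebraic counterpart of a conjecture of Siegel and Yao [SY], that in high dimension the two-ball and volume inequalities are the only obstructions to packing a symplectic ball by balls.

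For at most $2^N$ points the answer is yes [CLO]. For more points, the exact results known to us concern equal multiplicities. Evain [E] treats the case where the number of points is an $N$th power. OpenAI [O1, O2] recently proved Nagata's conjecture, and showed that on any polarized variety the volume is the only obstruction for sufficiently many points of equal multiplicity. The explicit form given by Ito [It] (see also [LU]) requires $3^N$ points in $\mathbf P^N$. Applied to the blow up of one point, it allows one rational multiplicity to differ from the rest, but the number of points required then grows with the denominator.

Put
$$s_N=\left\lfloor\frac{2^{N-3}-2}{N-1}\right\rfloor-1,$$
so that $s_7=1$, $s_8=3$, $s_9=6$, $s_{10}=13$ and $s_{20}=6897$. We prove (see Theorem 3.6):

*If $m_0$ is the largest multiplicity and $m_1,\dots,m_r$ take at most $s_N$ different values, then $D$ is nef if and only if $(*)$ holds.*

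There is no restriction on the number of points or on the sizes of the multiplicities. In particular, $m_0$ may exceed $d/2$, and equality may hold in both parts of $(*)$. We do not settle the question when the number of different values is unrestricted.

In Section 4 we compare this with the earlier results. We find, for $N\ge7$:

- the Seshadri constant of every ample real class on the one-point blow up of $\mathbf P^N$, at any number $r\ge2$ of very general points; and
- the exact range of $r$ in which that constant equals the volume bound.

In Section 5 we deduce a version of Iarrobino's inequality with unequal multiplicities.

Several ideas in the proof are borrowed. Colliding points along a curve is the method of [H], and Lemma 2.1 is a weighted form of Biran's gluing argument [Bi]. The idea of extracting a real parameter from a degenerating curve, and using it to change the axes of a simplex one at a time, is due to OpenAI [O1, O2]; see also [It]. Our estimate of poles in Lemma 3.4 is of the kind Bruce [Br] uses for a cycle of curves. The new ingredients are a single degeneration with exponentially many independent parameters, and Lemma 3.2, which removes points without shortening the transverse axes.

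## 2. Background

Throughout, $n=N-1$. Coordinates on $\mathbf C^N$ are $z,y_1,\dots,y_n$, and $u$ denotes a vector of $n$ nonnegative integers, with sum $|u|$.

Let $W$ be a finite dimensional space of rational functions on an $N$-dimensional variety, and let $\mathbf m$ be a list of positive numbers. We write $\gamma(W,\mathbf m)$ for the dimension of the subspace of functions with multiplicities at least $\mathbf m$ at general points. This is the nullity of a matrix of Taylor coefficients, so special points can only give a larger subspace.

The number $\gamma$ is nondecreasing in $W$. It is unchanged by birational maps and by extension of the ground field. If a basis of $W_t$ converges to a basis of $W_0$, then $\gamma(W_t,\mathbf m)\le\gamma(W_0,\mathbf m)$ for $t$ near $0$.

In particular, suppose $Y$ is one of a system of local coordinates. Let $\operatorname{in}W$ be the span of the lowest terms of the expansions of members of $W$ in powers of $Y$. Rescaling $Y$ shows that
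$$\gamma(W,\mathbf m)\le\gamma(\operatorname{in}W,\mathbf m).\tag{1}$$

Given positive reals $(c;a)=(c;a_1,\dots,a_n)$, give the monomial $z^ey^u$ the *weight* $e/c+\sum u_i/a_i$. We say that $\rho$ points of multiplicity $\nu$ *fill* $(c;a)$ if:

- $ca_1\cdots a_n=\rho\nu^N$; and
- no nonzero polynomial whose monomials all have weight less than $1$ has multiplicity at least $\nu$ at $\rho$ general points.

For example, they fill $(\rho\nu;\nu,\dots,\nu)$. To see this, put the points on the line $y=0$. The coefficient of $y^u$ then has degree less than $\rho(\nu-|u|)$ and at least that many zeros, so it vanishes.

**Lemma 2.1:** *Suppose $\rho$ points of multiplicity $\nu$ fill $(c;a)$. Let $W$ be regular at $(z_0,0)$, and let $W'\subset W$ consist of the functions whose Taylor series in $z-z_0,y$ has no monomial of weight less than $1$. Then for every list $\mathbf m$,*
$$\gamma\big(W,(\nu,\dots,\nu,\mathbf m)\big)\le\gamma(W',\mathbf m),$$
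*where $\nu$ is repeated $\rho$ times.*

**Proof:** We may take $z_0=0$. Fix general points for $\mathbf m$, and general points $P_1,\dots,P_\rho$. For real $t>0$ let $\phi_t(z,y)=(t^{1/c}z,t^{1/a_1}y_1,\dots,t^{1/a_n}y_n)$. Let $W_t\subset W$ be defined by the conditions $\mathbf m$ together with multiplicity $\nu$ at each $\phi_t(P_j)$.

Along some sequence $t\to0$, the $W_t$ converge in a Grassmannian to a space $W_0$. Its members satisfy the conditions $\mathbf m$, so it is enough to show that $W_0\subset W'$.

Let $F\in W_0$ be the limit of $F_t\in W_t$. Write $F_t\circ\phi_t=G_t+R_t$, where $G_t$ collects the monomials of weight less than $1$. Then $R_t=O(t)$ uniformly on compact sets. If $F\notin W'$, then $\|G_t\|/t\to\infty$. A subsequence of $(G_t+R_t)/\|G_t\|$ therefore converges to a nonzero polynomial with monomials of weight less than $1$ and multiplicity at least $\nu$ at each $P_j$. This is a contradiction. ◇

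**Lemma 2.2:** *Let $D=dH-\sum m_iE_i$, where $d$ and the $m_i$ are positive integers. If $h^0(X,tD)\le t^ND^N/N!+o(t^N)$, then $D$ is nef.*

**Proof:** For any class of this form, $H^i$ vanishes for $i\ge2$. Also, $H^1$ is the cokernel of the map sending a polynomial of degree at most $d$ to its jets of order $m_i-1$ at the points $p_i$. By Riemann–Roch, the hypothesis gives $h^1(tD)=o(t^N)$.

Raising the degree or lowering the multiplicities cannot enlarge this cokernel. So all higher cohomology of $tD'$ is $o(t^N)$ for every integral class $D'$ in the open cone $d'/d>m_i'/m_i>0$.

By [FKL, Theorem A], a divisor $B$ is ample if, for a very ample $A$ and all small rational $\tau\ge0$, the higher cohomology of $t(B-\tau A)$ is $o(t^N)$. Thus the integral classes in our cone are ample, and $D$ lies in its closure. ◇

## 3. The Main Result

By a *cone* $\mathcal C=(L;M_1,\dots,M_n)$ we mean a collection of $\mathbf R$-divisors of positive degree on $\mathbf P^1$, supported on a finite set of *marked points*. Its *length* is $\ell=\deg L$, its *heights* are $h_i=\ell/\deg M_i$, and its *volume* is $\ell h_1\cdots h_n$.

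Let $W(\mathcal C)$ be the space of sums $F=\sum f_u(z)y^u$ whose nonzero coefficients are rational functions satisfying
$$\operatorname{div}f_u+L-\sum u_iM_i\ge0.\tag{2}$$
Taking degrees shows that $\sum u_i/h_i\le1$ whenever $f_u\ne0$. If $\infty$ is the only marked point, then $W(\mathcal C)$ is spanned by the monomials of weight at most $1$ for $(\ell;h_1,\dots,h_n)$.

We use subscripts for the coefficients of a divisor. For each $p\in\mathbf P^1$, the formula
$$v_p(F)=\min_u\Big(\operatorname{ord}_pf_u-\sum u_iM_{i,p}\Big)$$
defines a valuation on $\mathbf C(z)[y]$. Condition (2) says that $v_p(F)\ge-L_p$ for all $p$.

We allow two kinds of extra condition in the definition of $W(\mathcal C)$.

- A cone is *truncated at* $\delta$ if we also require $\deg_{y_n}F\le\delta$.
- A cone has a *notch* $(c;a)$ at a marked point $o$, where $0<a_i\le h_i$, if we also require the left side of (2) to have coefficient at least $c(1-\sum u_i/a_i)$ at $o$. In this case we subtract $ca_1\cdots a_n$ from the volume.

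Let $\gamma(\mathcal C,\mathbf m)$ be the minimum of $\gamma(W(\mathcal C),\mathbf m)$ over all positions of the distinct marked points. We write $\mathcal C\preceq\mathcal C'$ if $\gamma(\mathcal C,\mathbf m)\le\gamma(\mathcal C',\mathbf m)$ for all $\mathbf m$. Each of the following operations preserves the volume and gives $\mathcal C\preceq\mathcal C'$.

**(a)** Add to $M_i$ an integral divisor of degree $0$ supported on the marked points. This amounts to multiplying $y_i$ by a rational function of $z$.

**(b)** Merge two marked points, adding their coefficients and keeping the notch if one of them has it. To justify this, choose $z$ so that all marked points are finite. The coefficient $f_u$ ranges over a space with basis
$$z^e\prod_p(z-p)^{-\lfloor\lambda_p\rfloor},\qquad 0\le e\le\sum_p\lfloor\lambda_p\rfloor,$$
where $\lambda_p$ is the order of pole allowed at $p$. As one marked point tends to another, these functions tend to independent functions satisfying the merged conditions.

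**(c)** If a notch at $o$ has $a_i=h_i$ for all $i$ and $c<\ell$, delete it, and replace $L$ by $L-co$ and $M_i$ by $M_i-(c/h_i)o$. The heights stay the same and the length becomes $\ell-c$.

The next two lemmas also preserve the volume. The first lowers a height, and the second raises an axis of a notch.

**Lemma 3.1:** *Let $\mathcal C$ be a cone without a notch. Suppose $M_i=A-\sigma o$, where $\sigma\ge0$ and $A$ is effective with $A_o=0$. Put $\lambda=1+\sigma h_i/\ell$. Then $\mathcal C\preceq\mathcal C'$, where $\mathcal C'$ has length $\lambda\ell$ and heights $h_i'=h_i/\lambda$ and $h_k'=h_k$ for $k\ne i$. The divisors of $\mathcal C'$ differ from those of $\mathcal C$ only at $o$, by amounts determined by $\sigma$, $\ell$ and the heights. Moreover:*

*(i) if $i\ne n$, a truncation is preserved;*

*(ii) if $i=n$, $\sigma>0$ and $\mathcal C$ is truncated at $h_n'$, then we may give $\mathcal C'$ the notch $(\mu^2\lambda\ell;\ \mu h_1,\dots,\mu h_{n-1},h_n')$ at $o$, where $\mu=1-1/\lambda$.*

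**Proof:** We apply (1) with $Y=y_i-1$, and afterwards rename $Y$ as $y_i$. Let $F=(y_i-1)^jG\in W(\mathcal C)$ with $j$ maximal, and write $G=\sum g_uy^u$. Let $u'$ be $u$ with its $i$th entry replaced by $j$. The lowest term of $F$ is then $\sum_ug_uy^{u'}$.

Since $v_p(y_i-1)=-A_p$ for all $p$, each nonzero $g_u$ satisfies
$$\operatorname{div}g_u+L-jA-\sum_{k\ne i}u_kM_k+\sigma u_i\,o\ \ge\ u_iA\ \ge\ 0.\tag{3}$$
We have $\deg A=\ell/h_i'$. Taking degrees in the first inequality of (3) therefore gives
$$u_i\le h_i\Big(1-\sum_ku_k'/h_k'\Big).\tag{4}$$
Substitute this bound for $u_i$ on the left of (3). The result is condition (2) for the exponent $u'$ and the divisors
$$L'=L+\sigma h_i\,o,\qquad M_i'=A+\frac{\sigma h_i}{h_i'}\,o,\qquad M_k'=M_k+\frac{\sigma h_i}{h_k}\,o\quad(k\ne i).$$
These have the required degrees. Statement (i) is clear.

In case (ii) we also have $u_n\le h_n'-j$. Using this in place of (4) improves the condition at $o$ by
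$$\sigma h_n\Big(\mu\big(1-j/h_n'\big)-\sum_{k<n}u_k/h_k\Big).$$
Since $\sigma h_n=\mu\lambda\ell$, this is the stated notch. ◇

**Lemma 3.2:** *Let $\mathcal C$ have a notch $(c;a)$ at $o$. Suppose $M_i=A+(c/h_i)o$, where $A$ is effective with $A_o=0$. Then $\mathcal C\preceq\mathcal C'$, where $\mathcal C'$ has the same divisors, and its notch is obtained by replacing $a_i$ by $h_i$ and $c$ by $ca_i/h_i$.*

**Proof:** Use $F$, $G$, $j$ and $u'$ as in the last proof. Since $M_i$ is effective, $v_p(y_i-1)=-M_{i,p}$ for all $p$. Hence
$$\operatorname{div}g_u+L-\sum u_k'M_k\ \ge\ u_iM_i\ \ge\ 0.$$
So (2) holds for the lowest term of $F$. Moreover, the coefficient $e$ of $o$ on the left satisfies
$$e\ge u_ic/h_i.\tag{5}$$

The notch condition says that $v(F)\ge c-L_o$, where $v$ is the valuation defined like $v_o$ with $M_{k,o}-c/a_k$ in place of $M_{k,o}$. As $a_i\le h_i$, we have $v(y_i-1)=0$. Thus $v(G)\ge c-L_o$, which means that
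$$e\ge u_i\Big(\frac c{h_i}-\frac c{a_i}\Big)+c\Big(1-\frac j{h_i}-\sum_{k\ne i}\frac{u_k}{a_k}\Big).\tag{6}$$
Add $1-a_i/h_i$ times (5) to $a_i/h_i$ times (6). The terms in $u_i$ cancel, and what remains is the new notch condition. ◇

For $A$ to be effective in Lemma 3.2, the number $c$ must not be too large. The next lemma lets us arrange this.

**Lemma 3.3:** *Let $n\ge2$ and $\nu\le h_i\le h$ for all $i$. Then $\rho$ points of multiplicity $\nu$ fill some $(c;a)$ with $a_i\le h_i$ for all $i$ and*
$$c\le\frac{\rho\nu^N}{h_1\cdots h_n}+2nh.$$

**Proof:** Suppose the points fill $(c;a)$ and $c\ge4a_i$. Let $a_i^*\le c^*$ be the positive numbers with sum $c$ and product $a_ic$, and put $a_k^*=a_k$ for $k\ne i$. Note that $a_i\le a_i^*\le2a_i$.

We claim that the points fill $(c^*;a^*)$. For some $\theta<1$, the monomials of weight less than $1$ for $(c^*;a^*)$ lie in the space of the cone with sole marked point $\infty$, length $\theta c^*$ and heights $\theta a^*_k$. Mark a new point $o$, add $\infty-o$ to $M_i$, apply Lemma 3.1 with $\sigma=1$, and merge $o$ with $\infty$. Here $\lambda=c/c^*$, so the resulting cone has length $\theta c$ and heights $\theta a_k$. No nonzero member of its space has the required multiplicities, which proves the claim.

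Start from $(\rho\nu;\nu,\dots,\nu)$, and repeat this replacement as long as some $i$ has $c\ge4a_i$ and $a_i^*\le h_i$. Each step lowers $c$ by at least $\nu$, so the process stops.

If at the end $c<4h$, we are done. Otherwise $h_i<a_i^*\le2h$ for every $i$, so $a_i=a_i^*(1-a_i^*/c)\ge h_i(1-2h/c)$. Then
$$\frac{\rho\nu^N}{h_1\cdots h_n}\ge c\,(1-2h/c)^n\ge c-2nh.\qquad◇$$

Lemmas 3.1 and 3.2 prescribe the real number $M_{i,o}$, while operation (a) changes it only by integers. The following degeneration supplies the fractional parts.

**Lemma 3.4:** *Let $T,d,b_2,\dots,b_n$ be positive integers, and let $w_1,\dots,w_T$ be any positive reals with sum $T$. Let $q_1,\dots,q_T\in\mathbf C$ be distinct, and put $B=T\infty+\sum w_jq_j$. Then*
$$(dT\infty;\ T\infty,\ b_2T\infty,\dots,b_nT\infty)\ \preceq\ (dB;\ 2B,\ b_2B,\dots,b_nB).$$
*The two cones have the same volume, and a truncation is preserved.*

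**Proof:** Extend scalars to the field $K$ of formal series $\sum c_\alpha t^\alpha$ with complex coefficients and real exponents, finitely many of which lie below any given bound. Put
$$\varepsilon_j=t^{1/w_j},\qquad P=\prod_j\big((z-q_j)^2-4\varepsilon_j\big),\qquad Y=y_1^2-P.$$
Repeated division by $Y$ writes each member of the first space as
$$\sum_u\varphi_u\,Y^{u_1}y_2^{u_2}\cdots y_n^{u_n},\qquad\varphi_u\in R_{e},\quad e=d-2u_1-\sum_{i\ge2}b_iu_i.$$
Here $R_e$ is the space of expressions $f(z)+g(z)y_1$ with $\deg f\le Te$ and $\deg g\le T(e-1)$. By (1), we may pass to the space of all such sums in which $Y$ is an independent variable and the $\varphi_u$ are functions on the curve $y_1^2=P$.

For $0\ne\varphi\in R_e$, substitute
$$y_1=\pm\prod_j(z-q_j)\big(1-4\varepsilon_j/(z-q_j)^2\big)^{1/2}$$
and expand in $t$. This gives two series $\varphi_\pm=t^{\alpha_\pm}(f_\pm(z)+\cdots)$. The nonzero rational functions $f_\pm$ are regular away from $\infty$ and the $q_j$, and have poles of order at most $Te$ at $\infty$. We claim that
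$$\operatorname{div}f_++eB\ge0.\tag{7}$$

Fix $j$, and write $z-q_j=\zeta+\zeta'$ with $\zeta\zeta'=\varepsilon_j$. Then $(z-q_j)^2-4\varepsilon_j=(\zeta-\zeta')^2$. Take $y_1$ to be $\zeta-\zeta'$ times the other $T-1$ factors above, which are power series in $z-q_j$. This expands $\varphi$ as a Laurent series $\sum c_b\zeta^b$ with $c_b\in K$.

Written in $\zeta$, this series is $\varphi_+$ after the substitution $z-q_j=\zeta+\varepsilon_j/\zeta$. Written in $\zeta'$, it is $\varphi_-$ after the substitution $z-q_j=\zeta'+\varepsilon_j/\zeta'$. Neither substitution alters the leading term in $t$.

For $b=\operatorname{ord}_{q_j}f_+$, the coefficient $c_b$ therefore has order $\alpha_+$ in $t$. Since $c_b\zeta^b=c_b\varepsilon_j^b(\zeta')^{-b}$, we get $\alpha_-\le\alpha_++b/w_j$. The same argument applies with the signs exchanged. With $\Delta=\alpha_+-\alpha_-$, we obtain
$$\operatorname{ord}_{q_j}f_+\ge-w_j\Delta,\qquad\operatorname{ord}_{q_j}f_-\ge w_j\Delta.$$
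But $\sum_j\operatorname{ord}_{q_j}f_-\le Te$, so summing the second inequality gives $\Delta\le e$. The first inequality now gives (7).

Next consider the matrix of Taylor coefficients, at some $z_0\in\mathbf C$ different from the $q_j$, of the series $\varphi_+$ as $\varphi$ runs over the monomial basis of $R_e$. The orders in $t$ of its nonzero maximal minors lie in the discrete monoid generated by the $1/w_j$. Choose a minor of least order, and change the basis so that the corresponding submatrix is the identity. By Cramer's rule, the new series involve no negative powers of $t$. Their values at $t=0$ are linearly independent, and they satisfy (7).

Use these bases for all $u$, and impose the multiplicities at points of the $+$ branch with general complex coordinates $z,Y,y_2,\dots,y_n$. Setting $t=0$ cannot increase the rank of the matrix of conditions. By (7), the functions obtained at $t=0$ belong to the space of the second cone, with $Y$ in place of $y_1$. The exponent of $y_n$ has not been changed at any stage. ◇

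**Proposition 3.5:** *Let $d,m_0,\dots,m_r$ be positive integers, and let $k\ge2$ be an integer. Suppose $m_1,\dots,m_r$ take $s$ different values, of which the largest is $m$, and that*
$$(s+1)(N-1)+2\le k^{N-3},\qquad d\ge km,\qquad d\ge m_0+m,\qquad D^N\ge0.$$
*Then $h^0(X,tD)\le t^ND^N/N!+O(t^{N-1})$.*

**Proof:** Put $T=k^{N-3}$, $\delta=d-m_0$ and $h=d/2$. Take $p_0$ to be the point at infinity on the $y_n$-axis. Then $h^0(X,D)=\gamma(\mathcal C,(m_1,\dots,m_r))$, where $\mathcal C=(d\infty;\infty,\dots,\infty)$ is truncated at $\delta$. We replace $\mathcal C$ by a sequence of other cones.

*Step 1: producing spare points.* For $i=2,\dots,n-1$ in turn, divide $h_i$ by $k$. To do so, mark a new point $o$, use (a) and Lemma 3.1 with the integer $\sigma=(k-1)\deg M_i$, and merge $o$ with $\infty$. We arrive at the first cone of Lemma 3.4, with $b_2=\cdots=b_{n-1}=k$ and $b_n=1$. That lemma gives a cone of length $2Td$ and heights $d/2,d/k,\dots,d/k,d$, still truncated at $\delta$.

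Let $g=(s+1)n+1$, so that $g<T$. We call $q_1,\dots,q_g$ *spare points*. Their weights $w_1,\dots,w_g\in(0,1]$ will be chosen below. The other weights are any positive numbers making the total $T$, and we merge their points with $\infty$. We also mark a new point $o$.

Every later use of Lemma 3.1 or 3.2 requires $M_i=A+\xi o$ with $A$ effective, where $\xi=-\sigma$ or $\xi=c/h_i$ is prescribed. We achieve this by spending the next spare point $q_j$, as follows.

Modulo $\mathbf Z$, the coefficient of $q_j$ in $M_i$ is still $w_j$, $2w_j$ or $kw_j$. So we can choose $w_j\in(0,1]$ such that merging $q_j$ with $o$ gives $M_{i,o}\equiv\xi\pmod{\mathbf Z}$. This choice depends only on $D$, $k$ and $w_1,\dots,w_{j-1}$. All the weights can therefore be fixed before Lemma 3.4 is applied.

Now use (a) to make $M_{i,o}=\xi$ and to put the coefficients at the unspent spare points in $[0,1)$. If at most $U$ spare points are unspent, the coefficient at $\infty$ is at least $\ell/h_i-\xi-U$. Thus we may apply
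$$\text{Lemma 3.1 whenever }\ell\ge Uh_i,\qqu\text{ Lemma 3.2 whenever }\ell-c\ge Uh_i.\tag{8}$$

*Step 2: the point $p_0$.* Here $U<T$ and all heights are at most $d$. Use Lemma 3.1(ii) to lower $h_n$ to $\delta$. With $\mu=m_0/d$, the new length is $\ell=2Td/(1-\mu)$. The notch has $c=\mu^2\ell$ and $ca_1\cdots a_n=m_0^N$.

Since $\ell-c=2Td(1+\mu)$, and Lemma 3.2 never increases $c$, condition (8) lets us raise $a_1,\dots,a_{n-1}$ to $h_1,\dots,h_{n-1}$. Delete the notch by (c). Then use Lemma 3.1 once more to lower $h_n$ to $\min(\delta,h)$.

We now have a cone of volume $d^N-m_0^N$, with $sn$ spare points left. Its heights satisfy $m\le h_i\le h$, and its length satisfies
$$\ell_0\ge2Td\ge4snh.$$

*Step 3: all but one of the remaining values.* Let $\nu_1,\dots,\nu_s$ be the values of $m_1,\dots,m_r$, with $\nu_j$ occurring $\rho_j$ times. Number them so that the quantities $x_j=\rho_j\nu_j^N/(h_1\cdots h_n)$ are nondecreasing. Since $D^N\ge0$, their sum is at most $\ell_0$. Hence
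$$\ell_j:=\ell_0-x_1-\cdots-x_j\ \ge\ (s-j)\ell_0/s\ \ge\ 4(s-j)nh.$$

Let $j<s$. Suppose the first $j-1$ values have been removed from the list, leaving a cone with the same heights, length $\ell_{j-1}$, and $U=(s-j+1)n$ spare points. By Lemmas 3.3 and 2.1, we may trade the $\rho_j$ points of multiplicity $\nu_j$ for a notch with $c\le x_j+2nh$. The notch is at a new marked point, which we merge with $o$. We have
$$\ell_{j-1}-c\ \ge\ \ell_j-2nh\ \ge\ \big(4(s-j)-2\big)nh\ \ge\ Uh.$$
By (8), we may raise all $n$ axes of the notch, after which $c=x_j$. Operation (c) then leaves a cone of length $\ell_j$ with the same heights.

*Step 4: the last value.* Put $\nu=\nu_s$. The length is now $\ell_{s-1}\ge4nh$, and $n$ spare points remain. Lemma 3.1 never decreases the length, so by (8) we may lower every height to $\nu$. By Lemma 2.1, we may then trade the last $\rho_s$ points for the notch $(\rho_s\nu;\nu,\dots,\nu)$.

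The volume of this notched cone is $D^N$. Taking degrees in (2) and the notch condition, we conclude that
$$h^0(X,D)\le\sum_{|u|\le\nu}\Big(1+\frac{D^N}{\nu^n}\Big(1-\frac{|u|}\nu\Big)\Big).$$
The hypotheses also hold for $tD$, with $t\nu$ in place of $\nu$. The integral of $1-|u|/\nu$ over the simplex $|u|\le\nu$ is $\nu^n/N!$, and the result follows. ◇

Our main theorem is now a short step away.

**Theorem 3.6:** *Let $D=dH-\sum m_iE_i$ be a real class with positive multiplicities.*

*(a) If $D$ satisfies the inequalities of Proposition 3.5 for some integer $k\ge2$, then $D$ is nef.*

*(b) Suppose $m_0$ is the largest multiplicity and $m_1,\dots,m_r$ take at most $s_N$ values. Then $D$ is nef if and only if $(*)$ holds.*

**Proof:** For rational $D$, part (a) follows from Proposition 3.5 and Lemma 2.2. A real $D$ is a limit of rational classes satisfying the same hypotheses: increase $d$ slightly, and approximate the multiplicities while keeping equal ones equal. Since the nef cone is closed, (a) follows.

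In (b), we have already seen that $(*)$ is necessary. Conversely, $(*)$ gives $d\ge m_0+m\ge2m$, so (a) applies with $k=2$. ◇

## 4. Comparisons

For an ample class $L$ on a variety $Z$, let $\varepsilon(L;r)$ be the largest $m$ such that $L-m(E_1+\cdots+E_r)$ is nef on the blow up of $Z$ at $r$ very general points. It is at most the volume bound $(L^N/r)^{1/N}$.

OpenAI's theorem, in the form [It, Theorem 1.1], says that this bound is attained for $r\ge2^NL^N$ when $L$ is very ample and $Z\ne\mathbf P^N$. On $\mathbf P^N$ it is attained for $r\ge3^N$.

**Proposition 4.1:** *Let $N\ge7$ and $r\ge2$. Let $L=dH-m_0E_0$ on the blow up of $\mathbf P^N$ at one point, with $d>m_0>0$ real. Then*
$$\varepsilon(L;r)=\min\Big\{d-m_0,\ \frac d2,\ \Big(\frac{L^N}r\Big)^{1/N}\Big\}.$$
*On $\mathbf P^N$ itself, $\varepsilon(H;r)=\min\{1/2,\ r^{-1/N}\}$.*

**Proof:** The upper bounds come from $(*)$. The lower bound for $L$ is Theorem 3.6(a) with $s=1$ and $k=2$, which applies because $2N\le2^{N-3}$. Letting $m_0$ tend to $0$ gives the lower bound for $H$. ◇

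So the volume bound for $L$ is attained exactly when
$$r\ge\frac{L^N}{\min(d-m_0,\ d/2)^N}.$$
For coprime integers $d$ and $m_0$, the threshold $2^NL^N$ is larger than this by the factor $\min(2d-2m_0,d)^N$. That factor is at least $2^N$, and it is unbounded near every ample ray. For irrational $m_0/d$, the earlier theorem gives no threshold at all. On $\mathbf P^N$, the threshold $3^N$ is replaced by the optimal value $2^N$.

## 5. Iarrobino's Conjecture

Iarrobino's conjecture [Ia] predicts, apart from a few exceptions in low dimension, that a hypersurface with multiplicity $m$ at $\rho\ge2^N$ general points has degree at least $m\rho^{1/N}$. For $N\ge7$, this is the case of equal multiplicities in the following statement. Write $d(\mathbf m)$ for the least degree of a hypersurface with multiplicities at least $\mathbf m=(m_0,\dots,m_r)$ at general points.

**Theorem 5.1:** *Let $m_0\ge m_1\ge\cdots\ge m_r$ be positive integers such that $m_1,\dots,m_r$ take at most $s_N$ values. Put $d_0=(\sum m_i^N)^{1/N}$, and suppose that $d_0\ge m_0+m_1$. Then*
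$$d(\mathbf m)\ge d_0\qquad\text{and}\qquad\lim_{t\to\infty}d(t\mathbf m)/t=d_0.$$

**Proof:** By Theorem 3.6(b), the class $D_0=d_0H-\sum m_iE_i$ is nef. If $dH-\sum m_iE_i$ is effective, then its intersection with $D_0^{N-1}$ is nonnegative. This intersection equals $(d-d_0)d_0^{N-1}$, so $d\ge d_0$. The same argument gives $d(t\mathbf m)\ge td_0$.

On the other hand, let $d>d_0$. For large $t$, there are more forms of degree $\lfloor td\rfloor$ than conditions imposed by $t\mathbf m$, so $d(t\mathbf m)\le td$. ◇

**Remark 5.2:** Some lower bound on $N$ is needed in Theorem 3.6(b). For nine points of $\mathbf P^3$, the class $D=9^{1/3}H-\sum E_i$ satisfies $(*)$. But the quadric $Q$ through the points has $D^2\cdot Q=2\cdot9^{2/3}-9<0$, so $D$ is not nef. We know of no such example with $N\ge4$. ◇
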